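# The dimension of the variety of $n$-dimensional algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the dimension of the variety of $n$-dimensional unital associative algebras, for every $n$ and in every characteristic. We do the same for commutative algebras, confirming a formula proposed by Poonen. In characteristic zero we also determine the dimension of the variety of $n$-dimensional Lie algebras for all large $n$. In each case we identify the largest irreducible components once $n$ passes a threshold, which is $7$ for associative and $11$ for commutative algebras.

## 1. Introduction

Agore and Militaru [AM] describe the algebras that contain a given algebra as a subalgebra, a problem dual to Hochschild's extension problem. Their aim is a recursive classification of finite-dimensional algebras, in particular of the *supersolvable* ones, which have a complete flag of subalgebras. They carry this out up to dimension three. We determine the exact size of the classification problem in every dimension.

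Let $\mathbf k$ be an algebraically closed field. Let $\mathrm{Alg}_n$ be the variety of associative multiplications on $\mathbf k^n$ that have a unit, $\mathrm{Com}_n$ the subvariety of commutative ones, and $\mathrm{Lie}_n$ the variety of Lie brackets on $\mathbf k^n$.

### Previous results

The irreducible components are known only for small $n$. See Gabriel [Ga] and Mazzola [Ma] for $\mathrm{Alg}_n$ with $n\le5$, the papers [CEVV, GKS] for $\mathrm{Com}_n$ with $n\le10$ (with restrictions on the characteristic), and [CD] for $\mathrm{Lie}_n$ with $n\le 7$.

For general $n$, Neretin [Ne] adapted the enumeration of $p$-groups by Higman and Sims [Hi, Si]. He found that the three dimensions are $\frac4{27}n^3$, $\frac2{27}n^3$ and $\frac2{27}n^3$, up to an error $O(n^{8/3})$. Poonen [Po] gave a full proof for $\mathrm{Com}_n$. He also proved an explicit lower bound, and proposed that the dimension is $n^2$ for $n\le 10$ and equals this bound for $n\ge11$ [Po, §9].

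For the related enumeration of finite rings, Blackburn and McLean [BM] obtained the error $O(n^{5/2})$. Recently Su and Xia [SX] and Li and Qiao [LQ] proved sharp asymptotic counts of $p$-groups, and [LQ] announces analogues for finite rings. These asymptotic counts do not give the exact dimension of any of the three varieties.

### New results

Put $D=D(d)=d^2$ in the associative case and $D=d(d+1)/2$ in the commutative case. Define
$$F(d,t)=tD-d^2-dt-t^2,\qquad M(m)=\max_{d+t=m}F(d,t).$$
The maximum is attained at $d=\lfloor 2m/3\rfloor$ and has the following values.

| $m$ | $M_{\rm ass}(m)$ | $M_{\rm com}(m)$ |
|---|---|---|
| $3r$ | $4r^3-7r^2$ | $2r^3-6r^2$ |
| $3r+1$ | $4r^3-3r^2-4r-1$ | $2r^3-4r^2-3r-1$ |
| $3r+2$ | $4r^3+r^2-4r-2$ | $2r^3-2r^2-5r-2$ |

Let $\mathcal Z(d,t)$ be the set of local algebras (commutative ones, in the commutative case) whose radical $N$ satisfies $\dim N/N^2=d$, $\dim N^2=t$ and $N^3=0$. In the following statements,
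$$d_n=\lfloor 2(n-1)/3\rfloor,\qquad t_n=n-1-d_n.$$

**Theorem A.** *In every characteristic,*
$$\dim\mathrm{Alg}_n=\begin{cases}n^2,&n\le6,\\ n^2+M_{\rm ass}(n-1),&n\ge7.\end{cases}$$
*For $n\ge7$, the components of maximal dimension are the closure of $\mathcal Z(d_n,t_n)$ and, when $n\equiv2\pmod 3$, also the closure of $\mathcal Z(d_n+1,t_n-1)$.*

For $n=7,8,9,10$ the dimensions are $53,75,107,145$. Local algebras over $\mathbf k$ are supersolvable, so the class introduced in [AM] contains the largest families of algebras in every dimension $n\ge 7$.

**Theorem B.** *In every characteristic,*
$$\dim\mathrm{Com}_n=\begin{cases}n^2,&n\le10,\\ n^2+M_{\rm com}(n-1),&n\ge11.\end{cases}$$
*For $n\ge11$, the closure of $\mathcal Z(d_n,t_n)$ is the only component of maximal dimension.*

This is the formula proposed by Poonen.

**Corollary.** *If $n\le10$, then $\dim\mathrm{Hilb}^n(\mathbb A^b)=nb$ for all $b\ge1$. If $n\ge11$ and $b\ge d_n$, then $\dim\mathrm{Hilb}^n(\mathbb A^b)=nb+M_{\rm com}(n-1)$, and exactly one component has this dimension.*

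For an alternating map $\beta:V\times V\to W$, let $H_\beta=V\oplus W$ be the corresponding two-step nilpotent Lie algebra. Let $E$ be its derivation acting as $1$ on $V$ and as $2$ on $W$.

**Theorem C.** *Let $\operatorname{char}\mathbf k=0$. For all sufficiently large $n$,*
$$\dim\mathrm{Lie}_n=\dim\mathrm{Com}_n-(n-1).$$
*The only component of maximal dimension is the closure of the set of algebras isomorphic to some $\mathbf kE\ltimes H_\beta$ with $\dim V=d_n$ and $\dim W=t_n$. Moreover, the isomorphism classes of $n$-dimensional Lie algebras depend on exactly $M_{\rm com}(n)+1$ parameters.*

We do not determine the threshold in Theorem C.

### Method

We combine the two dual operations of [AM]: extending a quotient and enlarging a subalgebra. Section 3 bounds the number of parameters in a central extension. Section 4 adjoins generators one at a time to a subalgebra that already contains all products; the use of such a subalgebra is due to Sims [Si]. The main point is that associativity removes an explicit number of parameters from every layer of the annihilator series except the last, and that these savings can be added. The resulting inequality, Proposition 4, has no error term.

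## 2. Preliminaries

All sets of algebras below are constructible. When we count parameters by successive choices, we are applying the fibre dimension inequality to successive projections.

For a $\mathrm{GL}_n$-stable set $X$ of multiplications on $\mathbf k^n$, put $\delta(X)=\dim X-n^2$. Suppose $\mathrm{GL}_n$ acts transitively, with stabiliser $H$, on a set of auxiliary data such as flags. Let $Y\subseteq X$ be the set of algebras adapted to one fixed datum. If every algebra in $X$ is adapted to a family of data of dimension at least $c$, then the incidence variety gives
$$\delta(X)\le\dim Y-\dim H-c. \tag{1}$$
Equality holds if the family always has dimension exactly $c$.

The next lemma is a geometric form of an argument of Sims.

**Lemma 1.**

(a) *Let $S$ be a subalgebra of a nilpotent associative or Lie algebra $Q$. If $S^2+Q^3=Q^2$, then $S^j=Q^j$ for all $j\ge2$.*

(b) *Let $\beta:V\times V\to U$ be a bilinear map whose values span $U$. Let $w_k$ be the largest dimension of $\langle\beta(y_i,y_j):i,j\le k\rangle$ over all $y_1,\dots,y_k\in V$. If $k\ge1$ and $w_k<\dim U$, then $w_{k+1}>w_k$.*

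*Proof.* (a) Suppose $S^j+Q^{j+1}=Q^j$. Modulo $Q^{j+2}$, the space $Q^{j+1}$ is then spanned by left-normed products of one element of $Q$ followed by $j$ elements of $S$. The product of the first two factors can be replaced by an element of $S^2$. Hence $S^{j+1}+Q^{j+2}=Q^{j+1}$. Induction and nilpotency give the claim.

(b) Take a long list of general vectors spanning $V$. Every sublist of length $k$ or $k+1$ attains $w_k$ or $w_{k+1}$. If these numbers are equal, each $(k+1)$-sublist gives the same subspace of $U$ as each of its $k$-sublists. Exchanging one vector at a time, we see that all $(k+1)$-sublists give the same subspace. Since $k+1\ge2$, it contains every $\beta(y_i,y_j)$, so it is $U$. ∎

Sections 3–6 treat the associative and commutative cases together, with these constants.

| case | $D$ | $q$ | $\eta$ |
|---|---|---|---|
| associative | $d^2$ | $4$ | $2$ |
| commutative | $d(d+1)/2$ | $9$ | $0$ |

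Put $K=D-d$ and $e(h)=\lfloor h^2/q\rfloor$. For positive integers $h,h'$ we have
$$e(h)\le\frac{h^2-1}{q-1},\qquad e(h)+e(h')\le e(h+h'-1). \tag{2}$$

Fix spaces $V,W$ of dimensions $d,t$. Let $Y(d,t)$ be the set of nilpotent multiplications on $N=V\oplus W$ with $N^2=W$. By (1), the local algebras $\mathbf k\oplus N$ obtained in this way form a set whose invariant $\delta$ is
$$\delta(d,t)=\dim Y(d,t)-d^2-dt-t^2 .$$
The multiplications with $N^3=0$ form an open subset of a vector space of dimension $tD$. So for $t\le D$, the set $\mathcal Z(d,t)$ is irreducible and has $\delta=F(d,t)$.

## 3. Central extensions

Let $Q$ be a nilpotent algebra with $\dim Q/Q^2=d$. Put $h_j=\dim Q^j/Q^{j+1}$ and
$$u(Q)=\dim Q^2,\qquad v(Q)=1+\sum_{j\ge2,\ h_j\ne0}(h_j-1).$$
A *cocycle* is a bilinear form $c$ on $Q$ with $c(xy,z)=c(x,yz)$. In the commutative case it must also be symmetric. Its *higher part* is its restriction to the pairs with at least one entry in $Q^2$. The cocycles with zero higher part form a space of dimension $D$.

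**Lemma 2.** *The higher parts of cocycles form a space of dimension at most $u(Q)+e(v(Q))$.*

*Proof.* Write $Q=\mathfrak m/I$, where $\mathfrak m$ is the free nonunital associative (respectively commutative) algebra on $d$ letters. A cocycle $c$ defines a functional $xy\mapsto c(\bar x,\bar y)$ on $\mathfrak m^2$. This functional determines $c$ and vanishes on $I'=\mathfrak mI+I\mathfrak m$. By (2), it suffices to prove
$$\dim\mathfrak m^2/I'\le D+\sum_{j\ge2}\bigl(h_j+e(h_j)\bigr).$$

We use the usual Gröbner basis count. Order the monomials by degree and then lexicographically. Call a monomial *standard* if it is not the smallest monomial of an element of $I$. There are $h_j$ standard monomials of degree $j$. Since $I'$ contains a power of $\mathfrak m$, the space $\mathfrak m^2/I'$ is spanned by the monomials all of whose proper factors are standard. There are $D$ of these in degree two. Fix $j\ge2$ and put $h=h_j$. We show that there are at most $h+h^2/q$ of them in degree $j+1$.

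*Associative case.* Regard each standard word of length $j$ as an arrow from its prefix of length $j-1$ to its suffix of length $j-1$. This gives a directed graph with $h$ arrows and no repeated arrows. We must count walks of length two. Let $\deg x$ be the sum of the indegree and outdegree of $x$. The number of walks is at most
$$\frac14\sum_x(\deg x)^2=\frac14\sum_{x\to y}(\deg x+\deg y).$$
For $x\ne y$, the sum $\deg x+\deg y$ is at most $h+2$ plus the number of loops at $x$ and $y$. In particular it is at most $h+4$.

If there are no loops, the sum over arrows is therefore at most $h(h+4)$. The same holds if there are at least two loops: arrange the looped vertices cyclically and apply the bound to consecutive ones. With exactly one loop, the sum is at most $(h-1)(h+3)+2(h+1)<h(h+4)$.

*Commutative case.* Write $h=\sum_{i=r}^j\binom{k_i}{i}$ with $k_j>\dots>k_r\ge r\ge1$. By Macaulay's theorem [BH, Theorem 4.2.10], the number of monomials in question is at most $h+\sum_i\binom{k_i}{i+1}$.

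For $k\ge i\ge2$ we have $\binom ki\ge\binom{k-i+2}2\ge3(k-i)$, and hence
$$\binom k{i+1}=\frac{k-i}{i+1}\binom ki\le\frac19\binom ki^2 .$$
If the term $i=1$ occurs, put $b=k_1$ and $T=\binom{k_2}2\ge\binom{b+1}2$. Then $\binom b2\le b^2(b+2)/9\le(b^2+2bT)/9$. Adding these inequalities gives $\sum_i\binom{k_i}{i+1}\le h^2/9$. ∎

**Lemma 3.** *We have $\delta(d,0)=-d^2$, and for $t\ge1$,*
$$\delta(d,t)\le\delta(d,t-1)+K-1+e(t-1).$$

*Proof.* Every $N\in Y(d,t)$ annihilates some line in $W$ on both sides. Choose the line, using $t-1$ parameters. Then choose the quotient algebra in $Y(d,t-1)$. Finally choose the cocycle, using at most $D+t-1+e(t-1)$ parameters by Lemma 2. The subtracted term $d^2+dt+t^2$ grows by $d+2t-1$. ∎

## 4. The main estimate

Let $N\in Y(d,t)$ with $t\ge1$, and define $l$ by $N^{l+1}\ne0=N^{l+2}$. Define the annihilator series by
$$W_l=0,\qquad W_{i-1}=\{w\in W:Nw+wN\subseteq W_i\}.$$
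Then $W_0=W$, and for $1\le i\le l$,
$$N^{i+2}\subseteq W_i,\qquad N^{i+1}\not\subseteq W_i. \tag{3}$$
The *type* of $N$ is the sequence of positive integers $a_i=\dim W_{i-1}/W_i$. Put
$$u_i=a_1+\dots+a_i,\qquad v_i=u_i-i+1,$$
so that $u_0=0$, $v_0=1$ and $a_i\le v_i\le u_i$ for $i\geq 1$. By (3), the algebra $Q_i=N/W_i$ has $u(Q_i)=u_i$ and $v(Q_i)=v_i$.

**Proposition 4.** *The local algebras with $d$ generators and radical of type $(a_1,\dots,a_l)$ satisfy*
$$\delta\le-d^2+\sum_{i=1}^l\Bigl(a_i\bigl(K-a_i+e(v_{i-1})\bigr)-s_i\Bigr), \tag{4}$$
*where*
$$s_i=\tfrac12a_i(d-v_i)(d+v_i-a_i+\eta)$$
*if $i<l$ and $v_i<d$, and $s_i=0$ otherwise.*

*Proof.* Fix a basis $x_1,\dots,x_d$ of $V$ and a splitting $W=L_1\oplus\dots\oplus L_l$ with $\dim L_i=a_i$. Let $Y$ be the set of multiplications in $Y(d,t)$ whose annihilator series is $W_i=\bigoplus_{j>i}L_j$. Put $\kappa_i=u_i+e(v_i)$. We will prove
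$$\dim Y\le\sum_{i=1}^l\bigl(a_i(D+\kappa_{i-1})-s_i\bigr). \tag{5}$$
The choice of the flag $(W_i)$ contributes $\sum a_iu_{i-1}$ further parameters, and $2\sum a_iu_{i-1}=t^2-\sum a_i^2$. So (5) implies (4).

**Step 1: general position.** The connected group $\mathrm{GL}(V)$ acts on $Y$. We may therefore impose finitely many open conditions, provided that each holds for every $N$ in some basis of $V$. We impose two conditions for each $i<l$.

*(G1) If $v_i<d$, then $x_1,\dots,x_{v_i}$ generate a subalgebra of $Q_i$ whose square is $Q_i^2$.*

To see that this can be arranged, apply Lemma 1(b) to the product $V\times V\to Q_i^2/Q_i^3$. Its target has dimension at most $v_i$ and maps onto $W/W_1$. If some $x\in V$ has $x^2\notin W_1$, then $w_1\ge1$.

Otherwise the trilinear map $(x,y,z)\mapsto xyz\in W_1/W_2$ is alternating, and it is nonzero by (3). If $xyz\notin W_2$, then $xy,xz,yz$ are independent modulo $W_1$, as one sees by multiplying a relation by $z$, $y$ and $x$. So $w_3\ge3$.

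In either case Lemma 1(b) gives $w_{v_i}=\dim Q_i^2/Q_i^3$. Now Lemma 1(a) gives (G1).

For the second condition, note that left and right multiplication by $x_b$ induce maps $L_i\to W_i/W_{i+1}$. Let $\lambda_k$ be the codimension in $L_i$ of the common kernel of the left multiplications by $x_1,\dots,x_k$. Define $\rho_k$ in the same way using right multiplications, and $\tau_k$ using both.

*(G2) For $1\le k\le d$, we have $\tau_k\ge\min(k,a_i)$ and $\lambda_{k-1}+\rho_k\ge\min(k,a_i)$.*

Indeed, $\tau_d=a_i$ by the definition of $W_i$, so $\lambda_d+\rho_d\ge a_i$. Also $\rho_d\ge1$ by (3). Choosing vectors one at a time shows that a general basis satisfies $\lambda_k\ge\min(k,\lambda_d)$, and likewise for $\rho$ and $\tau$. This gives (G2).

**Step 2: the order of the choices.** Let $c_i$ be the $L_i$-component of the multiplication. It is an $L_i$-valued cocycle on $Q_{i-1}$. Let $P_i$ consist of $c_1,\dots,c_i$ together with the higher part of $c_{i+1}$. Then $P_0$ carries no information, and $P_l$ is the whole multiplication.

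Put $a_{l+1}=0$. It suffices to show that, given $P_{i-1}$, the datum $P_i$ depends on at most
$$a_iD-s_i+a_{i+1}\kappa_i$$
parameters.

If $i=l$ or $v_i\ge d$, choose $c_i$ on $V\times V$. This determines $Q_i$. Then choose the higher part of $c_{i+1}$ and apply Lemma 2.

Otherwise write $a=a_i$ and $v=v_i$. First choose $c_i(x_j,x_k)$ for $j,k\le v$. This determines the subalgebra
$$S=(\langle x_1,\dots,x_v\rangle\oplus W)/W_i\subseteq Q_i.$$
By (G1) and Lemma 1(a), we have $u(S)=u_i$ and $v(S)=v_i$. Next choose the higher part of $c_{i+1}|_S$. By Lemma 2 this takes at most $a_{i+1}\kappa_i$ parameters.

Call $y\in N$ *finished* if $yw$ and $wy$ are known modulo $W_{i+1}$ for every $w\in W$. These classes depend only on $w$ modulo $W_i$. At this point $x_1,\dots,x_v$ and all elements of $W$ are finished.

**Step 3: adjoining a generator.** Let $j>v$. Suppose that $x_1,\dots,x_{j-1}$ are finished and that their mutual products are known modulo $W_i$. We choose the $L_i$-components of the products
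$$x_jx_1,\ x_1x_j,\ x_jx_2,\ x_2x_j,\ \dots,\ x_jx_{j-1},\ x_{j-1}x_j,\ x_j^2$$
in this order. For $k<j$, associativity gives
$$x_b(x_jx_k)=(x_bx_j)x_k\quad(b<k),\qquad (x_kx_j)x_b=x_k(x_jx_b)\quad(b\le k).$$
Since $x_k$ is finished, the right sides are already known modulo $W_{i+1}$ when the product in brackets on the left is chosen. Hence $c_i(x_j,x_k)$ is confined to an affine subspace of $L_i$ of codimension $\lambda_{k-1}$. Similarly, $c_i(x_k,x_j)$ is confined to one of codimension $\rho_k$.

Once these products are chosen, $x_j$ is finished. Indeed, by (G1) each $w\in W$ is, modulo $W_i$, a known sum of products $x_by$ with $b\le v$ and $y\in\langle x_1,\dots,x_v\rangle\oplus W$. The product $x_j(x_by)=(x_jx_b)y$ is known modulo $W_{i+1}$ because $y$ is finished. The argument for $wx_j$ is symmetric.

Finally, the equations $x_bx_j^2=(x_bx_j)x_j$ and $x_j^2x_b=x_j(x_jx_b)$ for $b<j$ determine $c_i(x_j,x_j)$. This is because $j-1\ge v\ge a$, so that $\tau_{j-1}=a$.

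In the associative case, (G2) shows that the number of parameters saved at this stage is at least
$$\sum_{k=1}^j\min(k,a)=aj-\tfrac12a(a-1).$$
In the commutative case only the products $x_jx_k$ with $k\le j$ are chosen, and $\lambda_k=\tau_k$. The saving is at least
$$\sum_{k=1}^j\min(k-1,a)=aj-\tfrac12a(a+1).$$
In both cases the sum over $j=v+1,\dots,d$ is $s_i$. At the end all of $N$ is finished, so $P_i$ is known. This proves (5). ∎

**Corollary 5.** *Let $t\le d$. Assume $d\ge4$ in the associative case and $d\ge5$ in the commutative case. Then the local algebras with invariants $(d,t)$ and $N^3\ne0$ have $\delta<F(d,t)$.*

*Proof.* Here $l\ge2$. We have $F(d,t)=-d^2+tK-t^2$, and
$$t^2-\sum_i a_i^2=\sum_{i<l}2a_i(t-u_i),\qquad \sum_i a_i(v_{i-1}^2-1)=\sum_{i<l}(v_i^2-v_{i-1}^2)(t-u_i).$$
Also $v_i^2-v_{i-1}^2=(a_i-1)(2v_i-a_i+1)<a_i(2v_i-a_i)$, and $0<t-u_i\le d-v_i$. So (2) and (4) give
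$$\delta-F(d,t)<\sum_{i<l}a_i(d-v_i)\left(2+\frac{2v_i-a_i}{q-1}-\frac{d+v_i-a_i+\eta}2\right).$$
The bracket equals $(v_i+a_i+6-3d)/6$ in the associative case and $(3a_i-2v_i+16-4d)/8$ in the commutative case. Since $a_i\le v_i\le d-1$, it is at most $0$. ∎

## 5. Local algebras

Direct computation gives
$$F(d+1,t-1)-F(d,t)=\begin{cases}(d+1)(2t-d-2)&\text{(associative)},\\ \frac12(d+2)(2t-d-3)+1&\text{(commutative)}.\end{cases}$$
For $m\ge2$, the maximum $M(m)$ is therefore attained only at $d=\lfloor2m/3\rfloor$, with one exception: in the associative case with $m\equiv1\pmod3$, it is also attained at the next integer. Substitution gives the table in Section 1.

Put $f(m)=\max(0,M(m))$. Then $f(m)>0$ exactly when $m\ge m_0$, where $m_0=6$ in the associative case and $m_0=10$ in the commutative case. The table shows that $f$ is convex and nondecreasing, with $f(0)=0$. With $y=m-1$, it also gives, for $m\ge m_0$,
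$$f(m)-f(m-1)+1\ge\begin{cases}\frac49y(y-3)&\text{(associative)},\\ \frac19(2y^2-11y+5)&\text{(commutative)}.\end{cases} \tag{6}$$

We recall a fact from [Po, §4]. Pairs consisting of a point of $\mathrm{Com}_n$ and a generating $b$-tuple form an open subset of $\mathrm{Com}_n\times\mathbb A^{nb}$. This open set is a $\mathrm{GL}_n$-torsor over $\mathrm{Hilb}^n(\mathbb A^b)$. Hence
$$\dim\mathrm{Hilb}^n(\mathbb A^b)=nb+\delta(\text{algebras generated by }b\text{ elements}). \tag{7}$$

**Proposition 6.** *Let $m=d+t$. Then $\delta(d,t)\le f(m)$. If $m\ge m_0$, the local algebras of dimension $m+1$ that lie outside the sets $\mathcal Z(d,t)$ with $F(d,t)=M(m)$ have $\delta<f(m)$.*

*Proof.* We use induction on $m$. The case $m=0$ is trivial, so $d\ge1$. Corollary 5 settles all pairs $(d,t)$ in its range.

**Associative case, $m\le7$.** It remains to treat $d\le3$. For $d=3$, formula (4) gives:

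| type | $(2)$ | $(1,1)$ | $(3)$ | $(2,1)$ | $(1,2)$ | $(1,1,1)$ |
|---|---|---|---|---|---|---|
| bound | $-1$ | $-4$ | $0$ | $0$ | $-1$ | $-4$ |

Thus $\delta(3,2)\le-1$ and $\delta(3,3)\le0$. Lemma 3 supplies the other upper bounds for $\delta(d,m-d)$ in the next table, and they suffice.

| $m$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|
| $d=1$ | $-1$ | $-2$ | $-3$ | $-3$ | $-2$ | $1$ | $6$ |
| $d=2$ | | $-4$ | $-3$ | $-2$ | $0$ | $3$ | $8$ |
| $d=3$ | | | $-9$ | $-4$ | $-1$ | $0$ | $7$ |
| $f(m)$ | $0$ | $0$ | $0$ | $0$ | $0$ | $4$ | $11$ |

**Associative case, $m\ge8$.** We may assume $t>d$, so $1\le d\le y/2$. By Lemma 3, induction and (6), it suffices to show
$$d(d-1)+\tfrac14(y-d)^2<\tfrac49y(y-3).$$
The left side is convex in $d$. Its values at the endpoints are $(y-1)^2/4$ and $5y^2/16-y/2$. Both satisfy the inequality for $y\ge7$.

**Commutative case, $d\le2$.** Fogarty [Fo] proved that $\mathrm{Hilb}^n(\mathbb A^2)$ has dimension $2n$. So $\delta(d,t)\le0$ by (7).

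**Commutative case, $d=3$ and $1\le t\le6$.** Let $b_i$ be the $i$th summand in (4). We show that $\sum b_i\le9$, which gives $\delta(3,t)\le0$. Let $r$ be the first index with $v_r\ge3$ or $r=l$.

For $i<r$, the pair $(a_i,v_i)$ is $(1,1)$, $(1,2)$ or $(2,2)$, and $b_i$ is $-1$, $0$ or $-1$ respectively. Also $b_r\le a_r(3-a_r)\le2$. This settles the case $r=l$.

Suppose $r<l$. The type $(5,1)$ has $\sum b_i=-6$. For every other type we have $v_{i-1}\le4$ for all $i$, so $b_i\le3a_i$ for $i>r$. If $a_r\ge3$, then $b_r\le0$ and $t-u_r\le3$, so the sum is at most $9$. Otherwise $a_r=2$ and $u_r\ge4$, so the sum is at most $2+6$.

**Commutative case, remaining pairs with $m\le14$.** Lemma 3 gives $\delta(3,0)<0$ and $\delta(4,t)\le-16+5t<0$ for $t\le3$. For $d=t=4$, formula (4) gives:

| type | $(4)$ | $(3,1)$ | $(2,2)$ | $(1,3)$ | $(2,1,1)$ | $(1,2,1)$ | $(1,1,2)$ | $(1,1,1,1)$ |
|---|---|---|---|---|---|---|---|---|
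| bound | $-8$ | $-7$ | $-8$ | $-8$ | $-11$ | $-12$ | $-10$ | $-14$ |

Corollary 5 gives $\delta(5,5)=0$ and $\delta(6,6)=18$. These bounds start the rows of the next table, and Lemma 3 continues them. The table covers all remaining pairs.

| $m$ | 8 | 9 | 10 | 11 | 12 | 13 | 14 |
|---|---|---|---|---|---|---|---|
| $d=3$ | | $0$ | $6$ | $13$ | $22$ | $33$ | $46$ |
| $d=4$ | $-7$ | $-1$ | $6$ | $15$ | $25$ | $37$ | $51$ |
| $d=5$ | | | $0$ | $11$ | $24$ | $38$ | $54$ |
| $d=6$ | | | | | $18$ | $36$ | $55$ |
| $f(m)$ | $0$ | $0$ | $8$ | $19$ | $32$ | $51$ | $74$ |

**Commutative case, $m\ge15$.** We may assume $3\le d\le y/2$. As before, it suffices to show
$$\tfrac12d(d-1)+\tfrac19(y-d)^2<\tfrac19(2y^2-11y+5).$$
The left side is convex in $d$, with endpoint values $3+(y-3)^2/9$ and $11y^2/72-y/4$. The two resulting inequalities are $y^2-5y-31>0$ and $y^2-14y+8>0$. Both hold for $y\ge14$. ∎

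## 6. Proofs of Theorems A and B

**Proposition 7.** *The non-local algebras of dimension $n$ have $\delta\le f(n-1)$. The inequality is strict if $n-1\ge m_0$.*

*Proof.* We use induction on $n$. By the Wedderburn–Malcev theorem, every algebra has the form
$$A=\bigoplus_{i=1}^r\mathrm{Mat}_{n_i}(\mathbf k)\ \oplus\ \bigoplus_{i,j}\mathrm{Mat}_{n_i\times n_j}(\mathbf k)\otimes J_{ij},$$
where $J=\bigoplus J_{ij}$ is the radical of the associated basic algebra. Fix the numbers $n_i$ and $m_{ij}=\dim J_{ij}$. Let $Y$ be the set of nilpotent multiplications on $J$ with $J_{ij}J_{jk}\subseteq J_{ik}$ and all other products of summands zero.

For a given $A$, such decompositions correspond to systems of matrix units, up to the action of $\prod\mathrm{GL}(J_{ij})$. These systems form finitely many conjugacy classes under $A^\times$. The centraliser of each has dimension $r+\sum m_{ii}$. By (1), the algebras with these invariants have
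$$\delta=\dim Y-\sum_{i,j}m_{ij}^2-\Bigl(n-r-\sum_im_{ii}\Bigr). \tag{8}$$

*Case 1: some $n_i>1$.* Replace every $n_i$ by $1$. This leaves $Y$ unchanged, lowers $n$, and strictly increases (8). Now apply induction and Proposition 6.

*Case 2: all $n_i=1$, and $m_{ij}=0$ for $i\ne j$.* Then $A$ is a product of $r\ge2$ local algebras. This is the only case that occurs for commutative algebras. By (8), Proposition 6 and convexity,
$$\delta\le\sum_if(m_{ii})\le f(n-r)\le f(n-2).$$
This is at most $f(n-1)$, and strictly smaller if $n-1\ge m_0$.

*Case 3: all $n_i=1$, and some off-diagonal $J_{ij}$ is nonzero.* Then the diagonal summands do not generate $J$, so $J_{ij}\not\subseteq J^2$ for some $i\ne j$. Choose a hyperplane of $J_{ij}$ containing $J_{ij}\cap J^2$, using at most $m_{ij}-1$ parameters. Replacing $J_{ij}$ by this hyperplane gives a subalgebra $A'$ of codimension one. Denote its radical and invariants by $J'$, $m'_{ab}$ and $Y'$.

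Fix $x\in J_{ij}\setminus J'$. Since $x^2=0$, the algebra $A$ is determined by $A'$ and the products of $x$ with $J'$; this is a flag datum in the sense of [AM]. These products lie in $J^2\subseteq J'$, so they take at most
$$\sum_k\bigl(m'_{jk}m'_{ik}+m'_{ki}m'_{kj}\bigr)$$
parameters.

Divide the index pairs $(a,b)$ into two classes according to the parity of the number of entries equal to $j$. Each term above joins a pair from one class to a pair from the other, and no term is repeated. So the sum is at most $(\dim J')^2/4\le(n-3)^2/4$. Hence
$$\dim Y\le\dim Y'+m_{ij}-1+\lfloor(n-3)^2/4\rfloor .$$

The terms subtracted in (8) are larger by $2m_{ij}$ for $A$ than for $A'$. By induction,
$$\delta\le f(n-2)+\lfloor(n-3)^2/4\rfloor-2 .$$
For $n\le6$ this is at most $0$. For $n\ge7$ it is less than $f(n-1)$ by (6), because $(y-1)^2/4<4y(y-3)/9$ for $y=n-2\ge5$. ∎

Propositions 6 and 7 show that $\mathrm{Alg}_n$ and $\mathrm{Com}_n$ have dimension at most $n^2+f(n-1)$. If $n-1<m_0$, the orbit of $\mathbf k\times\dots\times\mathbf k$ attains this bound. If $n-1\ge m_0$, the sets $\mathcal Z(d,t)$ with $F(d,t)=M(n-1)$ attain it. They are irreducible and disjoint, and their complement has smaller dimension. This proves Theorems A and B. The Corollary follows from (7) and the torsor description that precedes it. ∎

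## 7. Lie algebras

In this section $\operatorname{char}\mathbf k=0$, $M=M_{\rm com}$ and $D=\binom d2$. With this value of $D$,
$$F_{\rm com}(d,t)=tD-d^2-t^2,\qquad M(m)=\tfrac2{27}m^3-\tfrac23m^2+O(m).$$

Let an algebraic group $G$ act on a constructible set $X$. The *number of parameters* is $\operatorname{par}X=\max_j(\dim X_j-j)$, where $X_j$ is the union of the orbits of dimension $j$. It is at most the dimension of any constructible set that meets every orbit. For an equivariant map $X\to X'$, it is at most $\operatorname{par}X'$ plus the largest number of parameters of a fibre under its stabiliser. If $X$ lies in a representation of $G$, then
$$\operatorname{par}X=\dim\{(\xi,x)\in\operatorname{Lie}G\times X:\xi x=0\}-\dim G. \tag{9}$$

### 7.1. Two-step algebras

Let $G=\mathrm{GL}(V)\times\mathrm{GL}(W)$ act on $B=\operatorname{Hom}(\Lambda^2V,W)$. For $\xi=(g,h)\in\operatorname{Lie}G$, put
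$$|\xi|=\min_{\lambda\in\mathbf k}\bigl(\operatorname{rank}(g-\lambda)+\operatorname{rank}(h-2\lambda)\bigr).$$
Let $B_r$ be the set of $\beta$ annihilated by some $\xi$ with $|\xi|\ge r$. The next lemma is a geometric counterpart of the estimate for average automorphism groups in [BLQR].

**Lemma 8.** *There is $c>0$ such that, for large $m$, for $m/4\le d,t\le m$ and for $r\ge1$,*
$$\operatorname{par}B_r\le F_{\rm com}(d,t)-crm^2 .$$
*The set $B\setminus B_1$ is open and dense, and $\operatorname{par}(B\setminus B_1)=F_{\rm com}(d,t)+1$.*

*Proof.* Given $\xi$, choose $\lambda$ minimising $r_1=\operatorname{rank}(g-\lambda)$, and put $r_2=\operatorname{rank}(h-2\lambda)$. The elements $\xi$ with given $(r_1,r_2)\ne(0,0)$ depend on $O((r_1+r_2)m)$ parameters.

Take a maximal list $y_1,\dots,y_k$ such that the $2k$ vectors $y_i,gy_i$ are independent, and let $U$ be the span of these $2k$ vectors. By maximality, $gy\in U+\mathbf ky$ for all $y\notin U$. So on a complement of $U$, the map $g$ agrees modulo $U$ with a scalar $\lambda'$. Then $(g-\lambda')V\subseteq U+gU$, which gives $r_1\le3k$.

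Suppose $\xi\beta=0$. Then $\beta(gy_i,z)=h\beta(y_i,z)-\beta(y_i,gz)$. Extend the $y_i,gy_i$ to a basis. The values $\beta(gy_i,z)$, for basis vectors $z$ outside $\{y_1,\dots,y_k\}$, are determined by the values that involve some $y_i$. This imposes at least $tk(d-k-1)/2\ge r_1(d-2)t/12$ independent linear conditions on $\beta$.

Also $\beta$ maps $\Lambda^2\ker(g-\lambda)$ into $\ker(h-2\lambda)$, which imposes $r_2\binom{d-r_1}2$ conditions.

Use the larger of the two bounds if $r_1\le d/2$, and the first bound otherwise. In both cases the codimension is at least a positive constant times $(r_1+r_2)m^2$. Hence the pairs $(\xi,\beta)$ with $\xi\beta=0$ and $|\xi|\ge r$ have dimension at most $tD-crm^2$.

The condition $|\xi|\ge r$ is open, so for $\beta\in B_r$ it holds for a general $\xi$ annihilating $\beta$. Now (9) gives the first assertion. The same count shows that $\dim B_1<tD$. The complement of $B_1$ is the open set on which the stabiliser has the least possible dimension, namely one. ∎

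### 7.2. Nilpotent algebras

Now let $Y(d,t)$ be the set of nilpotent Lie brackets on $N=V\oplus W$ with $N^2=W$, and let $m=d+t$. Call a subset of $Y(d,t)$ *negligible* if its dimension is at most $\frac2{27}m^3-2m^2$.

Apply Lemma 1(b) to $V\times V\to N^2/N^3$. Put $h=\dim N^2/N^3$, and let $s$ be the least $k\ge1$ with $w_k=h$. For $1\le k\le s$ we then have
$$k-1\le w_k\le h-(s-k). \tag{10}$$
Let $Z$ be the intersection of $W$ with the centre of $N$, and put $u=\dim W/Z$. As in Section 4, we may assume that the basis $x_1,\dots,x_d$ of $V$ is general.

**Lemma 9.**

(a) *For large $m$, the algebras outside a negligible set satisfy $|d-2m/3|\le m/100$ and $u\le11$.*

(b) *For bounded $t$, the algebras in $Y(d,t)$ with $N^3\ne0$ form a set of dimension at most $(t-1)D+O(d)$.*

*Proof.* **A first count.** This follows Sims [Si] and Neretin [Ne]. Fix $s$ and $h$, and choose a basis of $W$ adapted to the lower central series, using $O(m^2)$ parameters.

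Divide $x_1,\dots,x_d$ into $O(m^{1/3})$ blocks of size at most $m^{2/3}$. By (10), the brackets within the union of two blocks span a space of dimension at most $t-s+2m^{2/3}$. Choose these spaces first and then the brackets. In this way all the $[x_i,x_j]$ are chosen with at most $(t-s)d^2/2+O(m^{8/3})$ parameters.

Each coordinate of the bracket is a Lie cocycle $c$ on the quotient $Q$ defined by the earlier coordinates. The first $h$ coordinates have zero higher part. For a later coordinate, let $S_j\subseteq Q$ be the subalgebra generated by $x_1,\dots,x_j$.

By the cocycle identity, $\{y:c(y,Q^2)=0\}$ is a subalgebra. If it contains $S_{j-1}$, the same identity gives $c(x_j,S_{j-1}^2)=0$. So the higher part of $c$ is determined by the restrictions of the forms $c(x_j,\cdot)$ to complements of $S_{j-1}^2$ in $Q^2$. We have $S_s^2=Q^2$, and $\dim S_{j-1}^2\ge j-2$ for $j\le s$. Hence the higher part takes at most $s\dim Q^2-s^2/2+O(m)$ parameters.

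Here $\dim Q^2$ runs from $h\ge s-1$ to $t-1$, so the higher parts take at most $st(t-s)/2+O(m^2)$ parameters in all. The total dimension is therefore at most
$$\tfrac12\psi+O(m^{8/3}),\qquad\psi=(t-s)(d^2+st).$$

Rescale so that $d+t=1$ and $0\le s\le d$. There are three ranges.

- If $t\ge3/4$, then $\psi$ increases with $s$, so $\psi\le d(1-2d)\le1/8$.
- If $1/2\le t\le3/4$, then $\psi\le(t^2+d^2)^2/(4t)$. This bound is convex in $t$ and less than $4/27$ at both endpoints.
- If $t\le1/2$, then $\psi=td^2-s(d^2-t^2)-s^2t\le4/27$, with equality only at $d=2/3$, $s=0$.

By compactness, for large $m$ the algebras with $|d-2m/3|>m/100$ or $s>m/100$ are negligible.

**A second count.** Let $s\le b\le d$, and let $S$ be the subalgebra generated by $x_1,\dots,x_b$. Then $S^2=W$. Let $Z_S$ be the centraliser of $S$ in $W$, and let $u'$ be its codimension. For a general basis, $u'\ge\min(b,u)$.

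Choose $Z_S$ and the actions of $x_1,\dots,x_b$ on $W$, using at most $(b+1)u't$ parameters. Then choose all brackets $[x_i,x_j]$ with $i\le b$. These choices determine $S$. They also determine the action of each $x_j$ on $S$, since a derivation is determined by its values on generators. By the Jacobi identity, each remaining bracket $[x_j,x_k]$ is determined modulo $Z_S$. So the dimension is at most
$$tD-u'\left(\binom{d-b}2-(b+1)t\right). \tag{11}$$

For (a), take $b=\lceil m/100\rceil$. In the range left by the first count, the large bracket in (11) exceeds $m^2/6$. Since $tD\le\frac2{27}m^3$, the algebras with $u\ge12$ are negligible. For (b), take $b=t+1$ and note that $u'\ge1$. ∎

### 7.3. The number of parameters

Let $\mathcal G_m\subseteq\mathrm{Lie}_m$ be the set of algebras isomorphic to some $H_\beta$ with $d=\lfloor2m/3\rfloor$, $t=m-d$ and $\beta\notin B_1$. By Lemma 8, for large $m$ it is irreducible and $\operatorname{par}\mathcal G_m=M(m)+1$.

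**Proposition 10.** *For large $m$, we have $\operatorname{par}(\mathrm{Lie}_m\setminus\mathcal G_m)\le M(m)$. The non-solvable algebras have at most $M(m-3)+1$ parameters.*

*Proof.* Let $R$ be solvable. We use its nilshadow [AG]. Write $R=\bigoplus R_\alpha$ as the sum of the generalised weight spaces of a Cartan subalgebra. By Lie's theorem, each $\alpha$ extends to a character of $R$. Let $\sigma(x)$ be the derivation acting on $R_\alpha$ as the scalar $\alpha(x)$.

The elements $x-\sigma(x)$ form a subalgebra of $\sigma(R)\ltimes R$, and they act nilpotently on it. So
$$[x,y]'=[x,y]-\sigma(x)y+\sigma(y)x$$
defines a nilpotent Lie algebra $N$ on the same space. The maps $\sigma(x)$ are commuting semisimple derivations of $N$, and $R$ is recovered from $(N,\sigma)$.

Let $\rho$ be the dimension of a maximal torus $T$ of $\operatorname{Aut}N$. Maximal tori are conjugate, so the choice of $\sigma$ adds at most $\rho m\le m^2$ parameters to those of $N$. We need two facts about the action on $V=N/N^2$.

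1. The torus $T$ acts faithfully on $V$. So a general element of $\operatorname{Lie}T$ has at least $\rho$ distinct eigenvalues on $V$.
2. If $\sigma(x)\ne0$, then $\sigma(x)$ is not scalar on $V$. It is nonzero on $V$ because it is semisimple. It is not surjective on $V$, because a nonzero weight $\alpha$ vanishes both on its image and on $N^2$.

Negligible sets of algebras $N$ contribute at most $\frac2{27}m^3-m^2<M(m)$ parameters. By Lemma 9(a), we may assume $|d-2m/3|\le m/100$ and $u\le11$.

*Suppose $u=0$.* Then $N=H_\beta$. If $\sigma=0$, Lemma 8 and the uniqueness of the maximising pair $(d,t)$ give at most $M(m)$ parameters outside $\mathcal G_m$. If $\sigma\ne0$, the two facts show that $\beta\in B_r$ with $r=\max(1,\rho-1)$. The number of parameters is then at most $M(m)-crm^2+\rho m<M(m)$.

*Suppose $1\le u\le11$.* By Lemma 1 applied to $N/Z$, some set of at most $u+1$ elements $y_i$ generates a subalgebra $S$ with $S^2+Z=W$. The Jacobi identity gives
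$$N^3=[N,S^2]\subseteq[S,W]=\sum_i[y_i,W].$$
So $\dim N^3\le u(u+1)$.

Choose a $T$-stable decomposition $N=V\oplus Z'\oplus W'$ in which $Z'$ is a complement of $Z\cap N^3$ in $Z$, and $N^3\subseteq W'\subseteq W$. Then $t'=\dim W'$ is bounded. The bracket of $N$ is the sum of a map $\beta:\Lambda^2V\to Z'$ and the bracket of $N/Z'$, and the latter algebra has nonzero cube.

By the first fact, $\beta\in B_{\rho-1}$ if $\rho\ge2$. By Lemmas 8 and 9(b), the number of parameters is at most
$$F_{\rm com}(d,t-t')-c\max(0,\rho-1)m^2+(t'-1)D+\rho m+O(m).$$
This is at most $M(m)-D+O(m)$, which is less than $M(m)$. The solvable case is complete.

A non-solvable algebra is a semidirect product $\mathfrak s\ltimes R$, with $\mathfrak s$ semisimple, $R$ solvable and $\dim R\le m-3$. For given $R$ there are only finitely many such algebras of dimension $m$. Indeed, there are finitely many $\mathfrak s$, and Whitehead's lemma $H^1(\mathfrak s,\operatorname{Der}R)=0$ shows that every $\operatorname{Aut}R$-orbit of homomorphisms $\mathfrak s\to\operatorname{Der}R$ is open. The solvable case now gives the bound $M(m-3)+1$ for large $m$. ∎

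### 7.4. Proof of Theorem C

Proposition 10 gives the assertion about the number of parameters. For the dimension, put $m=n-1$. Perfect algebras are non-solvable, so for large $n$ they satisfy
$$\delta\le\operatorname{par}\le M(n-3)+1<M(m)+1-n .$$

Every other algebra $L$ has the form $\mathbf kx\ltimes H$, where $H$ is an ideal of codimension one. Let
$$P=\{(H,\partial):H\in\mathrm{Lie}_m,\ \partial\in\operatorname{Der}H\}.$$
Apply (1), taking as auxiliary datum a hyperplane together with a vector $x$ outside it. The stabiliser is $\mathrm{GL}_m$, and $x$ can be chosen in an $n$-dimensional family. So the algebras arising from a $\mathrm{GL}_m$-stable subset $P'\subseteq P$ that is closed under changing $x$ have
$$\delta\le\dim P'-m^2-n .$$

For $H\in\mathcal G_m$, the derivations of $H$ are the maps $\lambda E+\nu$ with $\lambda\in\mathbf k$ and $\nu\in\operatorname{Hom}(V,W)$. Let $P^\circ\subseteq P$ be the set of such pairs with $\lambda\ne0$. Changing $x$ rescales $\partial$ and adds an inner derivation, so it preserves $P^\circ$ and its complement. By (9) and Proposition 10, the set $P^\circ$ is irreducible of dimension $m^2+M(m)+1$, and $P\setminus P^\circ$ has smaller dimension.

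On $P^\circ$, the derivation $\lambda E+\nu$ is conjugate to $\lambda E$ under $\operatorname{Aut}H$, so $L\cong\mathbf kE\ltimes H$. Also $H=[L,L]$ is the only ideal of codimension one, so equality holds in (1). These algebras therefore form an irreducible set with $\delta=M(n-1)+1-n$, and all other Lie algebras form a set with smaller $\delta$. Comparing with Theorem B completes the proof. ∎
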